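\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\mfd}{\mathcal{N}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\Dz}{\mathscr{D}}
\newcommand{\Hz}{\mathscr{H}}
\newcommand{\Max}{\mathscr{M}}
\newcommand{\Ep}{\bigwedge\nolimits}
\newcommand{\aleq}{\precsim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The half-harmonic map heat flow]{Global regularity and finite time blow-up for the half-harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

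\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Harmonic discs which meet a support manifold perpendicularly are the equilibria of the half-harmonic map heat flow, also called the Plateau flow. This flow is energy critical, and it has been asked whether it can develop singularities in finite time.

We show that the answer depends on the support manifold. For round spheres, the classical compact groups and the Grassmannians, every Lipschitz map on the line has a global smooth evolution, with no condition on the energy. On the circle the flow converges exponentially fast, so no bubble forms even at infinite time. In contrast, for every torus of revolution in $\R^3$ an open set of smooth initial data blows up in finite time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $D\subset\R^2$ be the unit disc and $\mfd\subset\R^N$ a smooth closed submanifold. The basic conformally invariant variational problem with Neumann data asks for the critical points of the Dirichlet energy among maps $U:D\to\R^N$ whose trace $u$ takes values in $\mfd$. They solve
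\begin{equation}\label{eq:neumann}
\begin{cases}
\Delta U=0&\text{in }D,\\
\partial_\nu U\perp T_u\mfd&\text{on }\partial D,
\end{cases}
\end{equation}
and they parametrize minimal discs with free boundary on $\mfd$. The Dirichlet-to-Neumann operator of $D$ is $\Lambda:=(-\Delta)^{\frac12}$. Hence the traces of solutions are the \emph{half-harmonic maps}, that is, the critical points of
\[
\En(u):=\frac12\int_D|\nabla U|^2=\frac12\int_{\Sph^1}u\cdot\Lambda u ,
\]
where $U$ is the harmonic extension of $u:\Sph^1\to\mfd$.

Although \eqref{eq:neumann} is critical, its weak solutions are regular. Scheven \cite{Scheven} proved this by reflection, and Da Lio and Rivi\`ere \cite{DLR} by working with the nonlocal equation on the boundary. Schikorra \cite{Schikorra} extended the second approach to systems $\Delta U=\Omega\cdot\nabla U$ with an antisymmetric potential $\Omega\in L^2$ and the boundary condition of \eqref{eq:neumann}.

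In this work we study the regularity question for the gradient flow of $\En$,
\begin{equation}\label{eq:flow}
\partial_tu=-\Pi(u)\Lambda u,\qquad u(\cdot,0)=u_0 .
\end{equation}
Here $\Pi(p)$ is the orthogonal projection onto $T_p\mfd$. The domain is $\R$, and maps on $\Sph^1$ are regarded as $2\pi$-periodic maps on $\R$.

Global weak solutions of sphere-valued flows of this type were constructed by Schikorra, Sire and Wang \cite{SSW}. Wettstein \cite{Wettstein1,Wettstein2} proved regularity for small energy and analysed the concentration of energy. For large data the general result is the following.

\begin{theorem}[Struwe \cite{Struwe}]\label{th:struwe}
Assume that $\mfd$ has trivial normal bundle. For any $u_0\in H^{\frac12}(\Sph^1,\mfd)$ there is a global weak solution of \eqref{eq:flow} with non-increasing energy. For $t>0$ it is smooth away from finitely many points of space-time, at which non-constant half-harmonic maps bubble off.
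\end{theorem}

This leaves open whether singular points ever occur, see \cite{Struwe,Wettstein2}. Other critical flows point in both directions. The harmonic map heat flow from a disc into $\Sph^2$ can blow up in finite time, by Chang, Ding and Ye \cite{CDY}. The Yang--Mills flow in dimension four cannot, by Waldron \cite{Waldron}. Sire, Wei and Zheng \cite{SWZ} studied concentration as $t\to\infty$ for solutions of \eqref{eq:flow} from $\R$ into $\Sph^1$, and conjectured that there is no blow-up in finite time.

Our first result proves this conjecture, for spheres of every dimension. On the circle it also excludes blow-up at infinite time. The class of solutions is specified in Section~\ref{ss:notation}.

\begin{theorem}\label{th:sphere}
Let $\mfd=\Sph^{N-1}$, $N\ge2$, and let $u_0:\R\to\mfd$ be Lipschitz.
\begin{enumerate}
\item There is a unique solution of \eqref{eq:flow} on $[0,\infty)$. For $t>0$ the map $u(\cdot,t)$ is real analytic, it extends meromorphically to the strip $\{|\im z|<t\}$, and with $C=C(\mfd)$
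\begin{equation}\label{eq:gradient}
\|\partial_xu(\cdot,t)\|_\infty\le\frac Ct\,\exp\big(C\,t^2\,\|\partial_xu_0\|_\infty^2\big).
\end{equation}
\item If $u_0$ is $2\pi$-periodic, then there are a smooth half-harmonic map $u_\infty:\Sph^1\to\mfd$ and constants $\delta,C_k>0$, depending on $u_0$, so that
\[
\|u(\cdot,t)-u_\infty\|_{C^k}\le C_k\,e^{-\delta t}\qquad\text{for all }t\ge1,\ k\in\mathbb N .
\]
\end{enumerate}
\end{theorem}

Part (1) does not require finite energy. Our second result shows that for other targets the singular points of Theorem~\ref{th:struwe} do occur. To our knowledge these are the first finite time singularities of \eqref{eq:flow}. We write points of $\R^N=\Cx\times\R^{N-2}$ as $p=(p_1,p_2)$.

\begin{theorem}\label{th:blowup}
Let $\mfd\subset\{|p_1|\ge1\}$ be closed and connected. Assume that $\mfd$ contains the circle $\Sph^1\times\{0\}$ and a point $q$ with $|q_1|>1$. Then for every $T>0$ there is a non-empty $C^1$-open set of maps $u_0\in C^\infty(\Sph^1,\mfd)$ for which \eqref{eq:flow} has no smooth solution on $\Sph^1\times[0,T]$.
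\end{theorem}

The flow commutes with similarities of $\R^N$. So Theorem~\ref{th:blowup} applies to every torus of revolution $\{(|p_1|-R)^2+p_2^2=r^2\}\subset\R^3$, $0<r<R$.

Theorem~\ref{th:sphere} is a special case of a result for maps into orthogonal matrices. We equip $\R^{d\times d}$ with the Hilbert--Schmidt scalar product.

\begin{theorem}\label{th:master}
Let $L\subset\R^{d\times d}$ be a linear subspace such that
\begin{equation}\label{eq:jordan}
ab^Ta\in L\qquad\text{for all }a,b\in L,
\end{equation}
and let $\mfd$ be a connected component of $L\cap O(d)$. Then all conclusions of Theorem~\ref{th:sphere} hold for $\mfd$.
\end{theorem}

Let us record two consequences before we describe the proofs. For $L$ we may take all real, complex or quaternionic $n\times n$ matrices, or the Hermitian ones, or the complex diagonal ones. This gives

\begin{corollary}\label{co:groups}
The conclusions of Theorem~\ref{th:sphere} hold for $SO(n)$, $U(n)$ and $Sp(n)$, for the real, complex and quaternionic Grassmannians embedded as Hermitian involutions, and for the Clifford tori $(\Sph^1)^n\subset\Cx^n$.
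\end{corollary}

On the other hand, Theorem~\ref{th:blowup} applies to the tori
\[
\Big\{\big((1+\varepsilon-\varepsilon\cos\vartheta)\,e^{i\varphi},\ e^{i\vartheta}-1\big):\ \varphi,\vartheta\in\R\Big\}\subset\Cx^2,\qquad\varepsilon>0 .
\]
Thus an arbitrarily small analytic perturbation of the target can destroy Theorem~\ref{th:master}.

Next, the solution of Theorem~\ref{th:struwe} is smooth for small $t>0$. If $\mfd$ is a sphere, then \eqref{eq:gradient}, applied from such a time on, shows that there is no first singular time. Half-harmonic maps from $\Sph^1$ to $\Sph^1$ are finite Blaschke products or their conjugates \cite{MS}, so we obtain

\begin{corollary}
For any $u_0\in H^{\frac12}(\Sph^1,\Sph^{N-1})$ the solution of Theorem~\ref{th:struwe} is smooth for all $t>0$ and converges smoothly as $t\to\infty$. For $N=2$ the degree is constant along the flow, and the limit is a Blaschke product, or the conjugate of one, with that degree.
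\end{corollary}

The proof of Theorem~\ref{th:master} uses neither a gauge nor a blow-up analysis. We observe that $\Lambda u-i\partial_xu$ extends holomorphically to the upper half-plane, and that \eqref{eq:flow} is a Riccati equation along the complex characteristics of $\partial_t+i\partial_x$. These characteristics move away from the real axis, and hence away from any singularity. We linearize the Riccati equation and find that $u$ is a quotient of holomorphic functions with denominator $e^{-w}$, where $w$ is the parabolic potential of the energy density. A comparison with a plurisubharmonic function then bounds $\partial_tw$ from above. This keeps the denominator away from zero.

Several ingredients have a history. The linearization of matrix Riccati equations is classical. The matrix formulation and the attention to poles are suggested by work on the half-wave maps equation, the Hamiltonian counterpart of \eqref{eq:flow}, see \cite{GL,BKL}. The bound for $\partial_tw$ is related to Bernstein's inequality for rational functions \cite{BE}, and plurisubharmonic functions are a known tool for inequalities of that kind \cite{Baran}. Theorem~\ref{th:blowup} follows an idea from the harmonic map heat flow, see Qing and Tian \cite{QT} and Topping \cite{Topping}: maps with small tension have no long necks, so a flow which is forced to keep such a neck cannot stay smooth.

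We do not determine the rate of blow-up, and we do not decide whether singularities occur when $\mfd$ is a general Jordan curve.

\subsection*{Outline of the paper}
In Section~\ref{s:master} we fix the notation and reduce Theorem~\ref{th:sphere} to Theorem~\ref{th:master}. In Section~\ref{s:apriori} we state three a priori estimates and derive Theorem~\ref{th:master} from them. They are proved in Sections~\ref{s:characteristics} and~\ref{s:bernstein}. Section~\ref{s:blowup} contains the proof of Theorem~\ref{th:blowup} and needs only the notation. The appendices treat short time existence and the plurisubharmonic function.

\section{The master equation for orthogonal matrices: Proof of Theorem~\ref{th:sphere}}\label{s:master}

\subsection{Notation}\label{ss:notation}
We write $z=x+is$, and $A\aleq B$ means $A\le CB$. For a bounded function $f$ on $\R$ let $f^h(x+is):=p_s*f(x)$ be the Poisson extension. If $f$ is smooth with bounded derivatives of all orders, then so is $f^h$ on $\{s\ge0\}$, and
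\[
\Lambda f(x)=-\partial_sf^h(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{f(x)-f(y)}{(x-y)^2}\,dy .
\]
For such $f$ with real components we set $\Dz f:=-(\partial_s+i\partial_x)f^h$. Then
\begin{equation}\label{eq:D}
\Dz f\text{ is holomorphic},\qquad|\Dz f|=|\nabla f^h|,\qquad\Dz f=\Lambda f-i\partial_xf\ \text{ on }\R .
\end{equation}
Since $|\nabla p_s|\le p_s/s$, we have
\begin{equation}\label{eq:poissongrad}
|\nabla f^h(x+is)|\le s^{-1}\|f\|_\infty .
\end{equation}
We use the maximum principle in the form of Phragm\'en and Lindel\"of. It applies, in a strip or a half-plane, to subharmonic functions which are bounded above and upper semicontinuous up to the boundary.

A \emph{solution} on $[0,T)$ is a continuous map $u:\R\times[0,T)\to\mfd$ with the following properties. The norm $\|u(\cdot,t)\|_{C^{3/4}(\R)}$ is bounded on compact subsets of $[0,T)$. For compact $J\subset(0,T)$ all derivatives of $u$ exist and are bounded on $\R\times J$. Finally, \eqref{eq:flow} holds. We call $u$ a \emph{smooth solution} if $J$ may also contain $0$.

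\subsection{The master equation}
\begin{lemma}\label{la:projection}
Let $L$ and $\mfd$ be as in Theorem~\ref{th:master}. Then $\mfd$ is a closed submanifold, and $\Pi(p)a=\frac12(a-pa^Tp)$ for all $p\in\mfd$, $a\in L$.
\end{lemma}
\begin{proof}
Left multiplication by $p^T$ is an isometry which preserves $O(d)$ and condition \eqref{eq:jordan}. So we may assume $p=I$. By \eqref{eq:jordan}, $L$ is then closed under transposition, and by induction it contains the powers $a^{k+2}=a\,a^ka$ of its elements. Hence $\exp$ and $\log$ preserve $L$, and $L\cap O(d)$ agrees with $\exp(L\cap so(d))$ near $I$. Thus $T_I\mfd=L\cap so(d)$. This space contains $\frac12(a-a^T)$ and is orthogonal to $\frac12(a+a^T)$.
\end{proof}

Since $\Lambda u$ takes values in $L$, the flow \eqref{eq:flow} becomes
\begin{equation}\label{eq:master}
\partial_tu=-\tfrac12\big(\Lambda u-u\,(\Lambda u)^Tu\big),\qquad u\in O(d).
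\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:sphere}]
For $a\in\R^N$ let $\gamma(a)$ be the sum of exterior and interior multiplication by $a$ on the exterior algebra of $\R^N$, which has dimension $d=2^N$. The matrices $\gamma(a)$ are symmetric and $\gamma(a)\gamma(b)+\gamma(b)\gamma(a)=2(a\cdot b)I$. Therefore
\[
\gamma(a)\gamma(b)^T\gamma(a)=2(a\cdot b)\,\gamma(a)-|a|^2\gamma(b),
\]
and $L:=\gamma(\R^N)$ satisfies \eqref{eq:jordan}. The linear map $\gamma$ is a multiple of an isometry, and it maps $\Sph^{N-1}$ onto $L\cap O(d)$. The claim follows from Theorem~\ref{th:master}.
\end{proof}

\section{A priori estimates: Proof of Theorem~\ref{th:master}}\label{s:apriori}
Let $u$ be a smooth solution of \eqref{eq:master} on $[0,T)$. Its energy density is
\[
\mu:=\frac12\tr(u^T\Lambda u)=\frac1{4\pi}\int_\R\frac{|u(x,t)-u(y,t)|^2}{(x-y)^2}\,dy\ \ge0 .
\]
We define
\begin{equation}\label{eq:w}
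w(\cdot,t):=\int_0^tp_{t-r}*\mu(\cdot,r)\,dr\ \ge0,\qquad\text{so that}\quad\partial_tw+\Lambda w=\mu ,
\end{equation}
and
\[
\beta(t):=\int_0^t\sup_{x\in\R}\big(|\nabla w^h|+d\,|\nabla u^h|\big)(x+ir,r)\,dr .
\]
Observe that at time $r$ the integrand of $\beta$ is evaluated at distance $r$ from the real axis.

For $a\in\Cx^{d\times d}$ let $\xi(a)\in\Ep^d\Cx^{2d}$ be the wedge product of the columns of the $2d\times d$ matrix $\binom Ia$. Its coordinates are, up to sign, the minors of $a$. One coordinate is $\xi_0(a)=1$, and with a suitable choice of signs there are coordinates $\xi_{jk}(a)=a_{jk}$. If $a\in O(d)$, then $\xi(a)$ is real and $|\xi(a)|^2=\det(I+a^Ta)=2^d$. We set
\begin{equation}\label{eq:X}
X:=e^{-w}\,\xi(u),\qquad\text{so that}\quad X_0=e^{-w},\quad u_{jk}=X_{jk}/X_0 .
\end{equation}
The first estimate controls numerator and denominator from above.

\begin{proposition}\label{pr:extension}
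For $0<t<T$ the map $X(\cdot,t)$ extends continuously to the strip $\{|\im z|\le t\}$, holomorphically in the interior, and
\[
|X(z,t)|\le2^{d/2}e^{\beta(t)}\qquad\text{for }|\im z|\le t.
\]
\end{proposition}

The second one controls the denominator from below.

\begin{proposition}\label{pr:onesided}
For $0<t<T$ and $x\in\R$,
\[
t\,\partial_tw(x,t)\le2d+\beta(t)+\sup_{y\in\R}w^h(y+it,t).
\]
\end{proposition}

In the periodic case both estimates can be made uniform in time.

\begin{proposition}\label{pr:periodic}
Assume that $u$ is $2\pi$-periodic and $T=\infty$. Then there are an integer $m\ge0$ and constants $C,\delta>0$ so that for all $t\ge0$
\[
\beta(t)\le C,\qquad\|w(\cdot,t)-mt\|_\infty\le C,\qquad0\le\En(u(\cdot,t))-2\pi m\le Ce^{-\delta t}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:master}]
\underline{Global existence.} We may assume that $u_0$ is not constant and, after rescaling $x$ and $t$ by the same factor, that $\|\partial_xu_0\|_\infty=1$. By Lemma~\ref{la:local} there is a unique maximal solution. It exists at least on $[0,3t_0]$, where $t_0=t_0(d)$, and there $\|\partial_x^ku(\cdot,t)\|_\infty\le C(k,d)\,t^{-k}$. In particular \eqref{eq:gradient} holds for $t\le3t_0$.

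We move the origin of time to $t_0$. This gives a smooth solution on a maximal interval $[0,T)$ with $T>2t_0$. Set
\[
M(t):=\sup_{\R\times[0,t]}w,\qquad S(t):=2d^2+M(t)+\beta(t).
\]
These functions are finite on $[0,T)$, and $S(t_0)\le C(d)$. For $t\ge t_0$, estimate \eqref{eq:poissongrad} and Proposition~\ref{pr:onesided} give
\[
\beta(t)\le\beta(t_0)+\int_{t_0}^t\frac{M(r)+d^{3/2}}r\,dr,\qquad
M(t)\le M(t_0)+\int_{t_0}^t\frac{2d+\beta(r)+M(r)}r\,dr .
\]
Thus $S(t)\le S(t_0)+2\int_{t_0}^tS(r)\frac{dr}r$, and Gronwall's lemma yields $S(t)\le S(t_0)\,(t/t_0)^2$. By \eqref{eq:X}, Proposition~\ref{pr:extension} and Cauchy's estimate,
\[
|\partial_xu|\aleq e^{w}\,|\partial_xX|\aleq t^{-1}e^{M(t)+\beta(t)}\le t^{-1}e^{Ct^2}\qquad\text{for }t_0\le t<T .
\]
If $T$ were finite, Lemma~\ref{la:local} would continue the solution beyond $T$. Hence $T=\infty$, and \eqref{eq:gradient} follows. Finally, we may move the origin of time to any positive time instead of $t_0$. Then Proposition~\ref{pr:extension} and \eqref{eq:X} give analyticity and the meromorphic extension.

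\underline{Convergence.} Let $u_0$ be periodic. By uniqueness $u$ is periodic, and again we may assume that it is a smooth solution. By Proposition~\ref{pr:periodic} the map $e^{mt}X$ is uniformly bounded on the real axis, and $e^{mt}X_0\ge c>0$ there. Together with Proposition~\ref{pr:extension}, this bounds the $k$-th Fourier coefficient of $e^{mt}X(\cdot,t)$ by $C\min\{1,e^{(m-|k|)t}\}$. So every $x$-derivative of $e^{mt}X$ is bounded uniformly in $t\ge1$, and by \eqref{eq:X} the same is true for $u$.

Since $\frac d{dt}\En(u)=-\|\partial_tu\|_{L^2(\Sph^1)}^2$, we have
\[
\int_t^{t+1}\|\partial_tu\|_{L^2(\Sph^1)}\le\big(\En(u(\cdot,t))-2\pi m\big)^{\frac12}\aleq e^{-\delta t/2}.
\]
Hence $u(\cdot,t)$ converges exponentially fast in $L^2$ to some $u_\infty$. The inequality $\|f\|_{C^k}^2\aleq\|f\|_{L^2}\|f\|_{H^{2k+2}}$ gives convergence in every $C^k$ at the rate $e^{-\delta t/4}$. Passing to the limit in \eqref{eq:flow} we find $\Pi(u_\infty)\Lambda u_\infty=0$.
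\end{proof}

\section{Complex characteristics: Proof of Proposition~\ref{pr:extension}}\label{s:characteristics}
We first show that $X$ solves a linear equation with holomorphic coefficients.

\begin{lemma}\label{la:linear}
There is a smooth family $B(z,t)$, $\im z\ge0$, $0\le t<T$, of endomorphisms of $\Ep^d\Cx^{2d}$, holomorphic in $z$, such that $\|B\|\le|\nabla w^h|+d\,|\nabla u^h|$ and
\begin{equation}\label{eq:linear}
(\partial_t+i\partial_x)X=BX\qquad\text{on }\R\times[0,T).
\end{equation}
\end{lemma}
\begin{proof}
Let $Z:=\frac12\Dz u$. From $u^Tu=I$ we get $u(\partial_xu)^Tu=-\partial_xu$ and $\tr(u^T\partial_xu)=0$. So by \eqref{eq:D} and \eqref{eq:master}, on the real axis,
\[
(\partial_t+i\partial_x)u=-Z+uZ^Tu,\qquad\tr(Z^Tu)=\mu .
\]
This Riccati equation can be written as
\[
(\partial_t+i\partial_x)\binom Iu=-A\binom Iu+\binom IuZ^Tu,\qquad
A:=\begin{pmatrix}0&Z^T\\Z&0\end{pmatrix}.
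\]
Let $\hat A(v_1\wedge\dots\wedge v_d):=\sum_jv_1\wedge\dots\wedge Av_j\wedge\dots\wedge v_d$. Then $\|\hat A\|\le d\|A\|\le d\,|\nabla u^h|$. When we take the wedge product of the columns, right multiplication by $Z^Tu$ contributes its trace. That is,
\[
(\partial_t+i\partial_x)\,\xi(u)=(\mu-\hat A)\,\xi(u).
\]
On the other hand $(\partial_t+i\partial_x)w=\mu-\Dz w$, by \eqref{eq:D} and \eqref{eq:w}. In the product $X=e^{-w}\xi(u)$ the two terms $\mu$ cancel, and \eqref{eq:linear} holds with $B:=\Dz w-\hat A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:extension}]
For $0\le s\le t<T$ we define $X(x+is,t):=Y(s)$, where $Y$ solves the linear ordinary differential equation
\[
Y'(r)=B(x+ir,\,t-s+r)\,Y(r),\qquad Y(0)=X(x,t-s).
\]
This is a smooth extension of $X$ to $\{0\le s\le t<T\}$. It is bounded for each fixed $t$, and
\begin{equation}\label{eq:transport}
(\partial_t+\partial_s)X=BX .
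\end{equation}
Set $G:=(\partial_s-i\partial_x)X$. Subtracting \eqref{eq:linear} from \eqref{eq:transport} shows that $G=0$ for $s=0$. Since $(\partial_s-i\partial_x)B=0$, differentiating \eqref{eq:transport} gives $(\partial_t+\partial_s)G=BG$. Hence $G\equiv0$, and $X(\cdot,t)$ is holomorphic for $0<s<t$.

For $s=0$ we have $|X|\le2^{d/2}$, because $w\ge0$. For $s=t$, Gronwall's lemma gives
\[
|X(x+it,t)|\le|X(x,0)|\,\exp\int_0^t\|B(x+ir,r)\|\,dr\le2^{d/2}e^{\beta(t)}.
\]
By the maximum principle the same bound holds for $0\le s\le t$. Since $X$ is real on the real axis, Schwarz reflection extends it to $|s|\le t$.
\end{proof}

\section{A Bernstein-type inequality: Proof of Propositions~\ref{pr:onesided} and~\ref{pr:periodic}}\label{s:bernstein}
We need a plurisubharmonic function of $\xi(a)$ which on $O(d)$ is linear in $a$. It is constructed in Appendix~\ref{s:psh}.

\begin{lemma}\label{la:psh}
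For each $p\in O(d)$ there is a plurisubharmonic function $\Theta_p:\Ep^d\Cx^{2d}\to[-\infty,\infty)$ with the following properties.
\begin{enumerate}
\item $\Theta_p(cY)=\log|c|+\Theta_p(Y)$ for $c\in\Cx$, and $\Theta_p(Y)\le\log(2^{d/2}|Y|)$.
\item $\Theta_p(\xi(a))=\frac12\tr(p^Ta)$ for $a\in O(d)$.
\item $\Theta_p(\xi(a))=\frac12\re\tr(p^Ta)+O(|a-p|^2)$ as $a\to p$ in $\Cx^{d\times d}$.
\item The truncation $\Theta_p^+:=\max\{\Theta_p,-d\}$ satisfies
\[
|\Theta_p^+(Y)-\Theta_p^+(Y')|\le C|Y-Y'|^{\frac1{2d}}\qquad\text{if }|Y-Y'|\le c,
\]
where $C,c>0$ depend only on $d$.
\end{enumerate}
\end{lemma}

Fix $t\in(0,T)$ and $x_0\in\R$, and let $p:=u(x_0,t)$. Suppressing $t$, we define
\begin{equation}\label{eq:F}
F(z):=\Theta_p(X(z))+w^h(z)-\tfrac12\tr\big(p^Tu^h(z)\big),\qquad0\le\im z\le t .
\end{equation}

\begin{lemma}\label{la:comparison}
If $0<\ell\le t$ and $F\le K$ on the line $\{\im z=\ell\}$, then $\partial_tw(x_0,t)\le K/\ell$.
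\end{lemma}
\begin{proof}
By Proposition~\ref{pr:extension} and Lemma~\ref{la:psh}, $F$ is subharmonic, upper semicontinuous and bounded above. By (1) and (2) it vanishes on the real axis. The maximum principle gives $F(x_0+is)\le Ks/\ell$ for $0\le s\le\ell$.

It remains to expand the left-hand side. Near $x_0$ let $a(z):=(X_{jk}/X_0)(z)$ be the holomorphic extension of $u$. Then $X=X_0\,\xi(a)$, by the identity theorem. Since $X_0$ is positive on the real axis,
\[
\log|X_0(x_0+is)|=-w(x_0)+O(s^2).
\]
Moreover $a(x_0+is)=p+is\,\partial_xu(x_0)+O(s^2)$, where $\partial_xu$ is real. So (1) and (3) yield
\[
\Theta_p(X(x_0+is))=-w(x_0)+\tfrac d2+O(s^2).
\]
For the harmonic terms in \eqref{eq:F} we have
\[
\begin{split}
w^h(x_0+is)&=w(x_0)-s\,\Lambda w(x_0)+O(s^2),\\
\tfrac12\tr\big(p^Tu^h(x_0+is)\big)&=\tfrac d2-s\,\mu(x_0)+O(s^2).
\end{split}
\]
In view of \eqref{eq:w} we arrive at $F(x_0+is)=s\,\partial_tw(x_0,t)+O(s^2)$. Now divide by $s$ and let $s\to0$.
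\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:onesided}]
By Lemma~\ref{la:psh}(1) and Proposition~\ref{pr:extension} we have $\Theta_p(X)\le d\log2+\beta(t)$. Also $|\tr(p^Tu^h)|\le d$. We conclude by Lemma~\ref{la:comparison} with $\ell=t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:periodic}]
Constants may depend on $u$, but not on $t$ or $x_0$. We denote by $\bar f$ the mean of a periodic function $f$. The function $\bar\mu(t)=\frac1{2\pi}\En(u(\cdot,t))$ decreases to a limit $\mu_\infty\ge0$, and $\bar w(t)=\int_0^t\bar\mu$. Let $m:=\lfloor\mu_\infty\rfloor$.

\underline{Rough bounds.} The periodic Poisson kernel is $\frac1{2\pi}\sum_ke^{-|k|s+ikx}$. Its explicit form shows that $f^h(x+is)\ge(1-2e^{-s})\bar f$ if $f\ge0$, and that
\[
|f^h(x+is)-\bar f|+|\nabla f^h(x+is)|\aleq e^{-s}\|f\|_{L^1(\Sph^1)}\qquad\text{for }s\ge1 .
\]
We apply this to $u$, and to $w^h(x+is,t)=\int_0^t\mu^h(x+i(s+t-r),r)\,dr$. We obtain
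\begin{equation}\label{eq:wlower}
w\ge\bar w-C
\end{equation}
and $|w^h-\bar w|+|\nabla w^h|+|\nabla u^h|\aleq e^{-s}$ for $s\ge1$. In particular $\beta(t)\le C$. Proposition~\ref{pr:onesided} now gives $\partial_tw\le(C+\bar w)/t$ for $t\ge1$, and the right-hand side tends to $\mu_\infty$. Thus
\begin{equation}\label{eq:wupper}
\sup_xw(x,t)\le\mu_\infty t+o(t)\qquad\text{as }t\to\infty .
\end{equation}

\underline{Approximation by a trigonometric polynomial.} By Proposition~\ref{pr:extension} the $k$-th Fourier coefficient of $X(\cdot,t)$ is bounded by $Ce^{-|k|t}$. Let $Q$ be the part of the Fourier series with $|k|\le m$. For $t\ge2$,
\[
|X-Q|\aleq e^{-(m+1)t}\qquad\text{on }\{0\le\im z\le1\}.
\]
Let $W$ be holomorphic in the upper half-plane with $\re W=w^h$, and set
\[
Y:=e^{imz+W}X,\qquad Y':=e^{imz+W}Q .
\]
Then $Y'$ is holomorphic and bounded in the whole upper half-plane. Since $\mu_\infty<m+1$, estimate \eqref{eq:wupper} shows that $|Y-Y'|$ is exponentially small in $t$ on $\{0\le\im z\le1\}$. By Lemma~\ref{la:psh}(4) there is $\delta>0$ so that for all large $t$
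\begin{equation}\label{eq:close}
|\Theta_p^+(Y)-\Theta_p^+(Y')|\le e^{-\delta t}\qquad\text{on }\{0\le\im z\le1\}.
\end{equation}

\underline{The sharp bound for $\partial_tw$.} The function $F':=\Theta_p^+(Y')-\frac12\tr(p^Tu^h)$ is bounded and subharmonic in the upper half-plane. On the real axis $\Theta_p(Y)=\frac12\tr(p^Tu)\ge-\frac d2$, so that $F'\le e^{-\delta t}$ there, by \eqref{eq:close}. Hence $F'\le e^{-\delta t}$ everywhere. On the line $\{\im z=1\}$ we use Lemma~\ref{la:psh}(1) and \eqref{eq:close} once more, and find
\[
F=m+\Theta_p(Y)-\tfrac12\tr(p^Tu^h)\le m+F'+e^{-\delta t}\le m+2e^{-\delta t}.
\]
Lemma~\ref{la:comparison} with $\ell=1$ gives, for all large $t$ and all $x_0$,
\[
\partial_tw(x_0,t)\le m+2e^{-\delta t}.
\]
Averaging in $x_0$ we get $m\le\mu_\infty\le\bar\mu(t)\le m+2e^{-\delta t}$, which is the claim for the energy. Integrating in $t$ instead we get $w\le mt+C$. The lower bound $w\ge mt-C$ follows from \eqref{eq:wlower}, because $\bar w\ge mt$.
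\end{proof}

\section{Finite time singularities: Proof of Theorem~\ref{th:blowup}}\label{s:blowup}
Let $\mfd$ be as in Theorem~\ref{th:blowup}. For a smooth map $u=(u_1,u_2):\Sph^1\to\mfd$ we denote by $\deg u$ the winding number of $u_1$ around $0\in\Cx$, and by $\tau(u):=\Pi(u)\Lambda u$ the tension. Norms are taken over $\Sph^1$, which we identify with $(-\pi,\pi]$. The main point is the following.

\begin{proposition}\label{pr:noneck}
If $\deg u=1$, then $\En(u)\ge\pi$. If $u^j:\Sph^1\to\mfd$ are smooth maps with $\deg u^j=1$, $\En(u^j)\to\pi$ and $\|\tau(u^j)\|_2\to0$, then $\max|u_1^j|\to1$.
\end{proposition}

A related no-neck theorem, for an interior tension and an exact boundary condition, is due to Jost, Liu and Zhu \cite{JLZ}. Below we use the M\"obius maps $\varphi_a(\zeta):=\frac{\zeta+a}{1+a\zeta}$, $0\le a<1$, which leave $\En$ and the degree invariant.

\begin{proof}[Proof of Theorem~\ref{th:blowup}]
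For $\varepsilon>0$ consider the $C^1$-open set
\[
\mathcal O_\varepsilon:=\big\{u_0\in C^\infty(\Sph^1,\mfd):\ \deg u_0=1,\ \En(u_0)<\pi+\varepsilon,\ \|u_0-q\|_2<\varepsilon\big\}.
\]
\underline{This set is not empty.} The loop $x\mapsto(e^{ix},0)$ has energy $\pi$. Reparametrizing it near $x=0$, we find a smooth loop $f$ of degree one with $\En(f)<\pi+\frac\varepsilon2$ which is constant on an interval $J$ around $0$. Let $\gamma:[0,1]\to\mfd$ be a smooth path from $f(0)$ to $q$. Points have zero $H^{\frac12}$-capacity, so there are $\chi\in C_c^\infty(J,[0,1])$ with $\chi=1$ near $0$ and $\En(\chi)$ arbitrarily small. Since $\En(\gamma\circ\chi)\aleq\En(\chi)$, for a suitable $\chi$ the loop $g:=f+\gamma\circ\chi-f(0)$ has energy less than $\pi+\varepsilon$. It takes values in $\mfd$, has degree one and equals $q$ near $x=0$. Then $g\circ\varphi_a\in\mathcal O_\varepsilon$ for $a$ close to $1$.

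\underline{Blow-up.} Fix $T>0$, and suppose that some $u_0\in\mathcal O_\varepsilon$ has a smooth solution $u$ on $[0,T]$. The degree stays one, so the energy stays above $\pi$ and $\int_0^T\|\partial_tu\|_2^2\le\varepsilon$. Hence for some $t\in[0,T]$ the loop $u^\varepsilon:=u(\cdot,t)$ satisfies
\[
\En(u^\varepsilon)<\pi+\varepsilon,\qquad\|\tau(u^\varepsilon)\|_2^2\le\varepsilon/T,\qquad\|u^\varepsilon-q\|_2\le\varepsilon+\sqrt{T\varepsilon}.
\]
Since $|q_1|>1$, Proposition~\ref{pr:noneck} shows that this is impossible for small $\varepsilon$.
\end{proof}

We turn to the proof of Proposition~\ref{pr:noneck}. Let $\Hz$ be the Hilbert transform on $\Sph^1$ and $\Max$ the maximal function. We use two standard facts, see \cite{Grafakos}. Both operators are bounded on $L^2(\omega\,dx)$, with norms controlled by the $A_2$-constant of the weight $\omega$. Moreover, Kolmogorov's inequality holds for measurable $A\subset\Sph^1$:
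\begin{equation}\label{eq:kolmogorov}
\int_A|\Hz g|^{\frac12}\aleq|A|^{\frac12}\,\|g\|_1^{\frac12}.
\end{equation}
For a periodic function $f$ we set
\[
G(f)(x):=\int_\R\frac{|f(x)-f(y)|^2}{(x-y)^2}\,dy,\qquad\text{so that}\quad\|G(f)\|_1=4\pi\,\En(f).
\]

\begin{lemma}\label{la:G}
For smooth periodic $f$ we have $G(f)\aleq\En(f)^{\frac12}\,\Max(\partial_xf)$.
\end{lemma}
\begin{proof}
Fix $x$ and $r>0$. Let $K:=\Max(\partial_xf)(x)$, and let $f_r$ be the mean of $f$ over $(x-r,x+r)$. Then $|f(x)-f(y)|\aleq K|x-y|$, and so $|f(x)-f_r|\aleq Kr$. Consequently,
\[
G(f)(x)\aleq K^2r+\int_{|x-y|>r}\frac{|f(y)-f_r|^2}{(x-y)^2}\,dy\aleq K^2r+r^{-1}[f]_{BMO}^2 ,
\]
where the last step is the John--Nirenberg inequality on dyadic intervals around $x$. We optimize in $r$ and use $[f]_{BMO}\aleq\En(f)^{\frac12}$.
\end{proof}

The Hopf differential of $u$ is the complex bilinear square $\Phi(u):=\Dz u\cdot\Dz u$. On the circle,
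\begin{equation}\label{eq:hopf}
\Phi(u)=|\Lambda u|^2-|\partial_xu|^2-2i\,\partial_xu\cdot\tau(u).
\end{equation}

\begin{lemma}\label{la:hopf}
For $\Phi=\Phi(u)$ and $K:=\int_{-\pi}^\pi|x|^{\frac34}\,|\im\Phi|\,dx$ we have $\int_{-\pi}^\pi|\Phi|^{\frac12}\aleq K^{\frac12}$.
\end{lemma}
\begin{proof}
The Fourier series of $\Dz u$ contains only frequencies $k\ge1$, so that of $\Phi$ contains only $k\ge2$. Hence for $\psi=\sin x$ and for $\psi=1-\cos x$ the function $\psi\Phi$ has only positive frequencies, and
\[
\psi\Phi=-\Hz g+ig,\qquad g:=\psi\im\Phi .
\]
With $\psi=1-\cos x$, inequality \eqref{eq:kolmogorov} gives the claimed bound on $\{|x|\ge\frac\pi2\}$.

Now let $\psi=\sin x$, $r\le\frac\pi2$ and $A_r:=\{\frac r2\le|x|\le r\}$. We split $g=g_1+g_2$, where $g_1$ is the restriction of $g$ to $\{|x|\le2r\}$. Then $\|g_1\|_1\aleq r^{\frac14}K$, and on $A_r$
\[
|\Hz g_2|\aleq\int_{2r<|y|\le\pi}\frac{|g(y)|}{|y|}\,dy\aleq r^{-\frac34}K .
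\]
By \eqref{eq:kolmogorov} we get $\int_{A_r}|\psi\Phi|^{\frac12}\aleq r^{\frac58}K^{\frac12}$, and therefore $\int_{A_r}|\Phi|^{\frac12}\aleq r^{\frac18}K^{\frac12}$. We sum over $r=2^{-k}\pi$, $k\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:noneck}]
Let $\deg u=1$, $\varepsilon:=\En(u)-\pi$ and $\eta:=\|\tau(u)\|_2$. Constants depend only on $\mfd$.

\underline{Normalization.} The harmonic extension of $u_1$ to $D$ has a zero $a$, since $\deg u\ne0$. After a rotation $0\le a<1$. Let $v:=u\circ\varphi_a$, with Fourier coefficients $\hat v_k\in\Cx^N$. Then $v_1$ has mean zero, so that $\pi\sum_{k\ne0}|\hat v_k|^2\ge\frac12\int|v_1|^2$. Let $f:=\sum_{|k|\ge2}\hat v_ke^{ikx}$. From $\En(u)=\En(v)=\pi\sum_k|k||\hat v_k|^2$ we obtain
\begin{equation}\label{eq:stability}
\varepsilon\ge\frac12\int_{\Sph^1}\big(|v_1|^2-1\big)+\frac12\En(f).
\end{equation}
Both terms on the right are non-negative. This proves the first claim.

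From now on $\varepsilon$ is small and $\eta\le1$. Since $\mfd$ is smooth and compact, $|(I-\Pi(p))(p-p')|\aleq|p-p'|^2$ for $p,p'\in\mfd$. So the normal part of $\Lambda v$ is bounded by $CG(v)$. Moreover $v-f$ is a bounded trigonometric polynomial of degree at most one. Thus
\begin{equation}\label{eq:pointwise}
|\Lambda v|\aleq1+|\tau(v)|+G(f).
\end{equation}

\underline{A weighted estimate.} Let $\sigma(x):=|1+ae^{ix}|$. The weights $\sigma^{\frac12}$ belong to $A_2$, uniformly in $a$, because $\sigma$ is comparable to $1-a+|e^{ix}+1|$. Write $\|\cdot\|_*$ for the norm of $L^2(\sigma^{\frac12}dx)$. By $\partial_xv=-\Hz\Lambda v$, \eqref{eq:pointwise}, Lemma~\ref{la:G} and \eqref{eq:stability},
\[
\|\partial_xv\|_*\aleq\|\Lambda v\|_*\aleq1+\|\tau(v)\|_*+\sqrt\varepsilon\,\big(1+\|\partial_xv\|_*\big).
\]
For small $\varepsilon$ the last term can be absorbed, and $\|\partial_xv\|_*\aleq1+\|\tau(v)\|_*$.

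We transform this back to $u$. On the circle $|\varphi_a'|=(1-a^2)/\sigma^2$ and $|\varphi_a-a|=(1-a^2)/\sigma$. So for any function $g$,
\[
\int_{-\pi}^\pi|e^{ix}-a|^{\frac32}\,|g|^2\,dx=(1-a^2)^{\frac12}\,\big\|\,|\varphi_a'|\,g\circ\varphi_a\big\|_*^2 .
\]
By conformal invariance, $|\varphi_a'|\,g\circ\varphi_a$ equals $\partial_xv$ for $g=\partial_xu$, and it equals $\tau(v)$ for $g=\tau(u)$. Since $|x|\aleq|e^{ix}-a|\le2$, we conclude
\[
\int_{-\pi}^\pi|x|^{\frac32}|\partial_xu|^2\,dx\aleq1+\eta^2\aleq1 .
\]
Now \eqref{eq:hopf}, the Cauchy--Schwarz inequality and Lemma~\ref{la:hopf} give $\int|\Phi(u)|^{\frac12}\aleq\sqrt\eta$.

\underline{Conclusion.} The integrals $\int|\Phi|^{\frac12}$ and $\int|\tau|$ are M\"obius invariant. By \eqref{eq:hopf} and \eqref{eq:pointwise},
\[
|\partial_xv|\le|\Lambda v|+|\Phi(v)|^{\frac12}\aleq1+|\tau(v)|+G(f)+|\Phi(v)|^{\frac12}.
\]
The last three terms have $L^1$-norm at most $C(\varepsilon+\sqrt\eta)$. Therefore
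\[
|v(x)-v(y)|\aleq|x-y|+\varepsilon+\sqrt\eta\qquad\text{for all }x,y .
\]
On the other hand, by \eqref{eq:stability} every interval of length $\sqrt\varepsilon$ contains a point where $|v_1|^2\le1+2\sqrt\varepsilon$. If $\varepsilon=0$, then $|v_1|\equiv1$. In either case $\max|u_1|=\max|v_1|\le1+C(\sqrt\varepsilon+\sqrt\eta)$, which proves the second claim.
\end{proof}

\appendix
\section{Short time existence}
\begin{lemma}\label{la:local}
Let $\mfd$ be as in Theorem~\ref{th:master}, and let $u_0:\R\to\mfd$ satisfy $\|u_0\|_{C^{3/4}}\le K$. There is $t_1=t_1(d,K)>0$ so that \eqref{eq:flow} has a solution on $[0,t_1)$ with $t^k\|\partial_x^ku(\cdot,t)\|_{C^{3/4}}\le C(k,d,K)$ for all $k\ge0$. Solutions are unique.
\end{lemma}
\begin{proof}
Write $\delta u:=u(x)-u(y)$, and for matrix-valued $u$ let
\[
\Gamma(u)(x):=\frac1\pi\int_\R\frac{(\delta u)^T\delta u}{(x-y)^2}\,dy .
\]
For smooth $u$ we have $\Gamma(u)=(\Lambda u)^Tu+u^T\Lambda u-\Lambda(u^Tu)$. So for $O(d)$-valued maps \eqref{eq:master} is equivalent to
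\begin{equation}\label{eq:semilinear}
\partial_tu+\Lambda u=\tfrac12\,u\,\Gamma(u).
\end{equation}
The right-hand side is a bounded cubic map from $C^{3/4}$ to the bounded continuous functions, and for $t\le1$
\begin{equation}\label{eq:smoothing}
\|t^k\partial_x^kp_t*f\|_{C^{3/4}}\le C_k\min\big\{\|f\|_{C^{3/4}},\ t^{-\frac34}\|f\|_\infty\big\}.
\end{equation}
Hence for small $t_1$ Duhamel's formula for \eqref{eq:semilinear} is a contraction on a ball in the space of continuous maps with finite norm $\sup_{t\le t_1}\|u(\cdot,t)\|_{C^{3/4}}$. This gives existence and uniqueness for \eqref{eq:semilinear}.

\underline{Smoothness.} We use the standard translation argument. For $|c|<1$ the map $u(x+ct,t)$ is the fixed point of the same contraction, with $p_t$ replaced by $p_t(\cdot+ct)$. By \eqref{eq:smoothing} this contraction depends smoothly on $c$, and hence so does its fixed point. Differentiating at $c=0$ gives the bounds for $t^k\partial_x^ku$. Bounds for the time derivatives follow from the equation.

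\underline{The constraint.} The function $f:=u^Tu-I$ vanishes for $t=0$ and solves
\[
\partial_tf+\Lambda f=\tfrac12\big(\Gamma(u)f+f\,\Gamma(u)\big).
\]
Since $\Gamma(u)$ is bounded, $f\equiv0$. For $O(d)$-valued $u$ one checks that $u(x)(\delta u)^T\delta u=\delta u\,(\delta u)^Tu(x)$. So $u$ also solves
\[
\partial_tu+\Lambda u=\frac1{4\pi}\int_\R\frac{u(x)(\delta u)^T\delta u+\delta u\,(\delta u)^Tu(x)}{(x-y)^2}\,dy .
\]
By polarization of \eqref{eq:jordan}, the right-hand side is $L$-valued whenever $u$ is. The contraction argument for this equation therefore shows that $u$ takes values in $L$. By continuity it takes values in $\mfd$.
\end{proof}

\section{A plurisubharmonic extension of the trace}\label{s:psh}
\begin{proof}[Proof of Lemma~\ref{la:psh}]
For a complex polynomial $P$ of degree at most $d$ let $\|P\|$ be its maximum modulus on the unit circle, and set
\[
\theta(P):=\frac1{2\pi}\int_0^{2\pi}\log|P(e^{i\alpha})|\,(1-\cos\alpha)\,d\alpha .
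\]
The weight is non-negative and has mean one. So $\theta$ is plurisubharmonic, $\theta(P)\le\log\|P\|$, and $\theta(P_1P_2)=\theta(P_1)+\theta(P_2)$.

For $\lambda\in\Cx$ the $d\times2d$ matrix $(\lambda I,-p^T)$ induces a linear map $\Ep^d\Cx^{2d}\to\Ep^d\Cx^d=\Cx$. Let $P_Y(\lambda)$ be its value at $Y$. This is a polynomial in $\lambda$ which depends linearly on $Y$, and
\[
\|P_Y\|\le2^{d/2}|Y|,\qquad P_{\xi(a)}(\lambda)=\det(\lambda I-p^Ta).
\]
We define $\Theta_p(Y):=\theta(P_Y)$. It is plurisubharmonic and satisfies (1).

\underline{Proof of (2) and (3).} We have $\Theta_p(\xi(a))=\sum_j\psi(\lambda_j)$, where $\lambda_j$ are the eigenvalues of $p^Ta$ and $\psi(\zeta)$ is the value of $\theta$ at the polynomial $\lambda-\zeta$. The power series of the logarithm gives
\[
\psi(\zeta)=\begin{cases}\frac12\re\zeta&\text{if }|\zeta|\le1,\\[2pt]\log|\zeta|+\frac12\re\frac1\zeta&\text{if }|\zeta|\ge1.\end{cases}
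\]
If $a\in O(d)$, then $|\lambda_j|=1$, and (2) follows. Both expressions equal $\frac12\re\zeta+O(|\zeta-1|^2)$ near $\zeta=1$. Since $|\lambda_j-1|\le|a-p|$, this gives (3).

\underline{Proof of (4).} If $P\ne0$ has the zeros $\zeta_j$, then $|P(\lambda)|\ge\|P\|\prod_j\frac{|\lambda-\zeta_j|}{1+|\zeta_j|}$. The integrals $\int_0^{2\pi}\big(\frac{1+|\zeta|}{|e^{i\alpha}-\zeta|}\big)^{\frac12}d\alpha$ are bounded uniformly in $\zeta\in\Cx$. So by H\"older's inequality
\[
\int_0^{2\pi}|P(e^{i\alpha})|^{-\frac1{2d}}\,d\alpha\aleq\|P\|^{-\frac1{2d}}.
\]
Together with $\log(1+r)\le2d\,r^{\frac1{2d}}$ this yields, for any $\tilde P$,
\[
\theta(\tilde P)\le\theta(P)+C\big(\|\tilde P-P\|/\|P\|\big)^{\frac1{2d}}.
\]
If $\theta(\tilde P)>-d$ and $\|\tilde P-P\|\le\frac12e^{-d}$, then $\|P\|\ge\frac12e^{-d}$. Hence for $\|\tilde P-P\|\le\frac12e^{-d}$ we always have
\[
\max\{\theta(\tilde P),-d\}\le\max\{\theta(P),-d\}+C\|\tilde P-P\|^{\frac1{2d}} .
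\]
Exchanging $P$ and $\tilde P$ we obtain (4).
\end{proof}

\end{document}
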